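\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\hE}{\widehat{\mathbb E}}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\gb}{\beta}
\newcommand{\gs}{\sigma}
\newcommand{\go}{\omega}
\newcommand{\gep}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tf}{\textsc{f}}
\newcommand{\ch}{\mathsf c}
\newcommand{\sh}{\mathsf s}
\newcommand{\tn}{\mathsf t}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
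\newcommand{\sC}{\mathsf C}
\newcommand{\sD}{\mathsf D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\mathrm{wt}}

\title[Ising wetting on a disordered wall]{Infinite order wetting transition\\ for the planar Ising model with a disordered wall}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the nearest neighbor Ising model in a half-plane, at any temperature below the critical one, with an inhomogeneous positive field on the boundary. For a constant field, Abraham found a second order wetting transition. We show that:
\\
-- For periodic fields the transition is still of second order.
\\
-- For non-degenerate IID fields bounded away from zero and infinity, however weak the disorder, the transition is of \emph{infinite order}. At distance $u$ from the wetting point, the excess free energy and the gap between the wall magnetizations of the two extremal states are at most $u^{c\log\log(1/u)}$.

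The proof starts from an exact representation of the Ising wall, with arbitrary nonnegative fields, by a killed Markov chain on the line. We then show that two replicas of this chain share a positive fraction of their contacts up to the wetting point, and that this is incompatible with any finite critical exponent.
\end{abstract}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

Consider a system with two coexisting phases, plus and minus, in contact with a wall that prefers the plus phase. If the bulk is in the minus phase, a film of plus phase covers the wall, and an interface separates the film from the bulk. When the preference is weak the interface is bound to the wall ({\sl partial wetting}). When it is strong the interface moves away and the film becomes infinitely thick ({\sl complete wetting}).

On a chemically heterogeneous wall the preference varies from site to site. One can argue in two ways about what this does to the transition.
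\begin{itemize}
\item[1--] Near the transition the interface makes very long excursions. It should then feel only an averaged wall, and the critical behavior should be the homogeneous one.
\item[2--] Long excursions are cheap, so the interface can choose where to touch the wall. It may use only a sparse family of exceptionally favorable stretches, and then there is no averaging.
\end{itemize}
In two dimensions the Harris criterion does not decide between the two, because the disorder is exactly marginal.

The question has been studied mostly for directed models, in which the interface is replaced by the graph of a random walk. For periodic inhomogeneities the first picture is correct, and Caravenna, Giacomin and Zambotti \cite{CGZ} give a detailed description through Markov renewal theory. They single out the disordered case as the main difficulty ahead. For IID inhomogeneities, opposite predictions were made in \cite{FLNO} and \cite{DHV}. Giacomin, Lacoin and Toninelli \cite{GLT} proved that disorder shifts the critical point, and Berger and Lacoin \cite{BL} found the size of the shift.

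Less is known about the {\sl order} of the transition. An essential singularity was predicted by Tang and Chat\'e \cite{TC} and by Derrida and Retaux \cite{DR}. It has been proved for a recursive toy model \cite{CDDHLS}, and a transition of infinite order has been found for directed polymers with bulk disorder \cite{Lac}. For directed wetting, the best published bound that we know of is the quadratic smoothing inequality \cite{GT,CdH}, which the homogeneous model also satisfies. See the open questions in \cite{BL}.

Here we show that the second picture is the right one for the Ising model itself, with no directedness assumption, at all subcritical temperatures.

\subsection{The model}
The spins $\gs_{i,j}=\pm1$ are indexed by $\Z\times\{0,1,\ldots\}$, and $\gs_i:=\gs_{i,0}$ are the wall spins. The formal Boltzmann weight is
\begin{equation}\label{eq:model}
\exp\Big(\gb\sum_{v\sim v'}\gs_v\gs_{v'}+\sum_i h_i\gs_i\Big),\qquad h_i=h\,\go_i ,
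\end{equation}
where the first sum is over nearest neighbor edges. Our conventions are as follows.
\begin{enumerate}
\item $\gb>\gb_c$ is fixed, that is $\sinh2\gb>1$. We write $m:=2\gb+\log\tanh\gb>0$ for Onsager's surface tension.
\item $h>0$ is the control parameter, and the {\sl charges} $\go_i$ take values in a fixed interval $[\go_-,\go_+]\subset(0,\infty)$. They are either periodic or IID. In the IID case their law is $\bbP$.
\item $\la\cdot\ra^\pm_{h,\go}$ are the infinite volume limits of \eqref{eq:model} with $\pm$ boundary conditions on the three other sides of large boxes resting on the wall. The same states with no wall field are denoted by $\la\cdot\ra_0^\pm$.
\end{enumerate}
We use freely the FKG and Griffiths inequalities, the mixing property of $\la\cdot\ra_0^+$, and Kramers--Wannier duality; see \cite{FV}.

\subsection{The free energy and the partial/complete wetting alternative}
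The cost of a stretch of wall in the minus phase, relative to the plus phase, is measured by
\begin{equation}\label{eq:fe}
\cZ_N:=\frac{\la\exp(\sum_{i=1}^Nh_i\gs_i)\ra_0^-}{\la\exp(\sum_{i=1}^Nh_i\gs_i)\ra_0^+},
\qquad\quad
\tf(h):=m+\lim_{N\to\infty}\frac1N\log\cZ_N .
\end{equation}
Thus $m-\tf(h)$ is the difference of the two wall tensions, and $\tf(h)$ is what the interface gains per unit length by binding to the wall.

\begin{proposition}\label{pr:fe}
The limit in \eqref{eq:fe} exists. In the IID case it holds a.s.\ and in $L^1$, and it is not random. The function $\tf$ is nonnegative, continuous and nonincreasing, and
\[
h_w:=\inf\{h>0:\tf(h)=0\}\in(0,\infty).
\]
\end{proposition}

Wetting is partial for $h<h_w$ and complete for $h\ge h_w$. For $\go\equiv1$, Abraham \cite{Ab} showed that $h_w$ solves
\begin{equation}\label{eq:abraham}
e^{2\gb}(\cosh2\gb-\cosh2h_w)=\sinh2\gb
\end{equation}
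and that $\tf$ vanishes quadratically at $h_w$. The general theory of the homogeneous wall is in \cite{FP,PV}, and inequalities for the tension of a disordered wall are in \cite{DT}.

\subsection{The order of the transition}
Periodic charges do not change Abraham's exponent.

\begin{proposition}[\bf Periodic wall]\label{pr:per}
If $\go$ is periodic, then $\tf(h_w-u)/u^2$ has a limit in $(0,\infty)$ as $u\searrow0$.
\end{proposition}

Our main result is that any amount of independent disorder makes the exponent infinite.

\begin{theorem}[\bf Disordered wall]\label{th:main}
Let $\gb>\gb_c$, and let the charges be IID in $[\go_-,\go_+]$ and not a.s.\ constant. There exist $c,u_0>0$, depending on $\gb$ and on the law of $\go_1$, such that
\begin{equation}\label{eq:main}
0<\tf(h_w-u)\le u^{\,c\log\log(1/u)}\qquad\text{for }0<u\le u_0 .
\end{equation}
In particular $\tf(h_w-u)=o(u^p)$ for every $p$.
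\end{theorem}

We do not expect the rate in \eqref{eq:main} to be optimal. The prediction of \cite{DR} is $\exp(-\mathrm{const}/\sqrt u)$, and we do not prove it.

\subsection{From free energy to infinite volume limits}
Partial wetting shows up in the Gibbs measures as non-uniqueness. The order parameter is
\[
\Delta(h):=\bbE\big[\go_0\big(\la\gs_0\ra^+_{h,\go}-\la\gs_0\ra^-_{h,\go}\big)\big],
\]
which vanishes linearly at $h_w$ for the homogeneous wall.

\begin{corollary}[\bf Infinite volume limits]\label{co:gibbs}
In the setting of Theorem~\ref{th:main}:
\begin{itemize}
\item if $h<h_w$, then $\la\cdot\ra^+_{h,\go}\ne\la\cdot\ra^-_{h,\go}$ a.s.;
\item if $h\ge h_w$, then a.s.\ there is only one Gibbs measure.
\end{itemize}
Moreover $\tf(h)=\int_h^\infty\Delta$, and $\Delta(h_w-u)\le u^{\,c\log\log(1/u)}$ for some $c>0$ and all small $u$.
\end{corollary}

\subsection{Outline of the paper}
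Section~\ref{sec:chain} represents the wall by a killed Markov chain. In Section~\ref{sec:bridges} we cut its trajectories into irreducible pieces, which gives a renewal structure. Section~\ref{sec:annealed} shows that at $h_w$ the mean weights of the pieces add up to more than one. This is the form that marginal relevance takes here.

Section~\ref{sec:overlap} contains two opposite estimates on the probability $p_x$ of a cut at $x$. First, inserting a piece into an IID sequence shows that $\sum p_x^2$ is on average comparable to $\sum p_x$. Second, for {\sl every} sequence of charges, the density of sites where $p_x$ is not small is at most $\tf^{1-o(1)}$. Since $\sum p_x$ controls the derivative of the free energy, the two together give roughly $|\tf'|\le\tf^{1-o(1)}$. Theorem~\ref{th:main} and Proposition~\ref{pr:per} are proved in Section~\ref{sec:order}, and Corollary~\ref{co:gibbs} in Section~\ref{sec:gibbs}.

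\section{A Markov chain representation of the wall}
\label{sec:chain}

It is known that integrating out the bulk leaves a one dimensional fermionic model on the wall, for any boundary field; see \cite{CF}. We need a representation with {\sl positive} weights. We derive it from the linear relations satisfied by the order--disorder correlations of Kadanoff and Ceva \cite{KC}; see also \cite{DD}.

\subsection{The transition kernel}
Set $\ch:=\cosh2\gb$, $\sh:=\sinh2\gb$, $\tn:=\tanh\gb=(\ch-1)/\sh$ and $\Lambda:=\ch^2/\sh>2$. Define $\gamma(k)>0$ by $\cosh\gamma(k)=\Lambda-\cos k$. One checks that $\gamma(0)=m$ and $e^{-\gamma(\pi)}=\tn(\ch-\sh)$. Define $\ell:\Z\to\mathbb R$ by
\begin{equation}\label{eq:ell}
\sum_n\ell(n)e^{-ikn}=\frac{e^{-\gamma(k)}-e^{-\gamma(\pi)}}{\tn\sh\,(1+\cos k)} .
\end{equation}
We have $e^{-\gamma}=\frac1\pi\int_{-1}^1\frac{\sqrt{1-y^2}}{\cosh\gamma-y}\,dy$, and the Fourier coefficients of $(\cosh\lambda-\cos k)^{-1}$ are $e^{-\lambda|n|}/\sinh\lambda$. The substitution $y=\Lambda-\cosh\lambda$ therefore gives
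\[
\ell(n)=\frac1{\pi\tn\sh}\int_m^{\gamma(\pi)}e^{-\lambda|n|}\,\frac{\sqrt{1-(\Lambda-\cosh\lambda)^2}}{1+\cosh\lambda}\,d\lambda .
\]
The density vanishes like a square root at $\lambda=m$. Hence $\ell$ is even and positive, and for some $c_\ell>0$
\begin{equation}\label{eq:tail}
e^{m|n|}\ell(n)\ \text{ decreases in }|n|,\qquad e^{m|n|}\ell(n)\sim c_\ell\,|n|^{-3/2}.
\end{equation}
Taking $k=0$ in \eqref{eq:ell}, we find $\varrho:=\sum_n\ell(n)=e^{-m}/\sh^2<1$.

Given fields $h_i\ge0$, let $q_i:=e^{-2h_i}$. We define a kernel on $\Z\times\{+1,-1\}$ by
\begin{equation}\label{eq:P}
\begin{split}
P\big((i,\gep),(j,\gep')\big)&:=q_i\,\ind_{\{j=i+\gep,\ \gep'=\gep\}}+(1-q_i)\,J_{\gep'}(j-i),\\
J_\gep(n)&:=\tfrac14\big(\ell(n)+\ell(n-\gep)\big).
\end{split}
\end{equation}
A particle at site $i$ with direction $\gep$ {\sl runs} one step with probability $q_i$, {\sl jumps} with probability $(1-q_i)\varrho$, and is killed otherwise.

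\subsection{The wall spins give an invariant measure}
Suppose that $h_i\ge0$ vanishes outside $[1,N]$, and let $\la\cdot\ra$ be the plus state with these fields. Put $\mu_x:=\exp(-2\sum_{i\le x}h_i\gs_i)$, so that $\cZ_N=\la\mu_N\ra$ by spin flip symmetry. Define
\[
v(i,+):=\la\mu_{i-1}\ind_{\{\gs_i=+1\}}\ra,\qquad v(i,-):=\la\mu_i\ind_{\{\gs_i=-1\}}\ra .
\]
The state $\la\cdot\ra$ has a local density with respect to $\la\cdot\ra_0^+$. So mixing gives
\begin{equation}\label{eq:mix}
\lim_{x\to+\infty}\la\mu_N\gs_x\ra=\cZ_N\,\la\gs_0\ra_0^+\ge0 .
\end{equation}

\begin{proposition}\label{pr:inv}
We have $vP=v$.
\end{proposition}

\begin{proof}
For $j\ge0$ let $\mu_{x,j}:=\mu_x\exp(-2\gb\sum_{0\le l<j}\gs_{x,l}\gs_{x+1,l})$ and
\[
\sC_j(x):=\la\mu_{x,j}\gs_{x,j}\ra,\qquad \sD_j(x):=\la\mu_{x,j}\gs_{x+1,j}\ra .
\]
The factor $\mu_{x,j}$ reverses the signs of some couplings. The high temperature expansion then shows that $\la\mu_{x,j}\ra\le1$, so $|\sC_j|,|\sD_j|\le1$.

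Fix $j$ and set $\sA(x):=\la\mu_{x,j+1}\gs_{x,j}\ra$ and $\sB(x):=\la\mu_{x,j+1}\gs_{x+1,j}\ra$. Since $e^{-2\gb\gs\gs'}=\ch-\sh\gs\gs'$,
\begin{equation}\label{eq:hor}
\sA=\ch\,\sC_j-\sh\,\sD_j,\qquad \sB=\ch\,\sD_j-\sh\,\sC_j .
\end{equation}
Let $\vartheta$ flip the spins $\gs_{x,0},\ldots,\gs_{x,j}$. This change of variables gives, for local $f$,
\[
\la\mu_{x,j+1}f\ra=\la\mu_{x-1,j+1}\,e^{-2\gb\gs_{x,j}\gs_{x,j+1}}\,f\circ\vartheta\ra .
\]
The choices $f=\gs_{x,j}$ and $f=\gs_{x,j+1}$ yield
\[
\sA(x)=-\ch\sB(x-1)+\sh\sD_{j+1}(x-1),\qquad \sC_{j+1}(x)=\ch\sD_{j+1}(x-1)-\sh\sB(x-1),
\]
that is
\begin{equation}\label{eq:ver}
\sh\,\sC_{j+1}(x)=\ch\sA(x)+\sB(x-1),\qquad \sh\,\sD_{j+1}(x-1)=\sA(x)+\ch\sB(x-1).
\end{equation}
Write $\mathsf Sf(x)=f(x-1)$. Then $(\sC_{j+1},\sD_{j+1})$ is the image of $(\sC_j,\sD_j)$ under
\[
\frac1\sh\begin{pmatrix}\ch&\mathsf S\\ \mathsf S^{-1}&\ch\end{pmatrix}\begin{pmatrix}\ch&-\sh\\-\sh&\ch\end{pmatrix},
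\]
a matrix with commuting entries, determinant $1$ and trace $2\Lambda-\mathsf S-\mathsf S^{-1}$. By the Cayley--Hamilton theorem, $\phi_j(x):=\sD_j(x-1)-\sC_j(x)$ satisfies
\[
\phi_{j+1}(x)+\phi_{j-1}(x)+\phi_j(x+1)+\phi_j(x-1)=2\Lambda\,\phi_j(x),\qquad j\ge1 .
\]
As $2\Lambda>4$, a bounded solution is determined by its boundary values, which are
\[
\phi_0(i)=\la(\mu_{i-1}-\mu_i)\gs_i\ra=(1-q_i)\big(v(i,+)+v(i,-)\big).
\]
These have finite support, so the solution is given in Fourier variables by $\hat\phi_j=e^{-j\gamma}\hat\phi_0$.

Let $\psi:=\sD_0-\sC_0$. From \eqref{eq:hor} and \eqref{eq:ver} with $j=0$,
\[
\phi_1(x)=\tn\big(\sB(x-1)-\sA(x)\big)=e^{-\gamma(\pi)}\phi_0(x)+\tn\sh\big(\psi(x)+\psi(x-1)\big).
\]
Put $g:=\ell*\phi_0$ and $\tilde\psi(x):=\frac12(g(x)+g(x+1))$. By \eqref{eq:ell}, the last identity says that $\psi(x)+\psi(x-1)=\tilde\psi(x)+\tilde\psi(x-1)$. Both $\tilde\psi$ and, by \eqref{eq:mix}, $\psi$ vanish at $+\infty$. Hence $\psi=\tilde\psi$.

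Finally, $\la\mu_i\ind_{\{\gs_i=+1\}}\ra=q_iv(i,+)$ and $\la\mu_i\ind_{\{\gs_{i+1}=-1\}}\ra=q_{i+1}v(i+1,-)$. Therefore
\[
v(i+1,+)-q_iv(i,+)=v(i,-)-q_{i+1}v(i+1,-)=\frac{\psi(i)}2=\frac{g(i)+g(i+1)}4 ,
\]
and this is $vP=v$.
\end{proof}

\begin{rem}\rm
As a check, take a constant field and let $\hat J_\gep:=\sum_nJ_\gep(n)e^{mn}$. The chain tilted by $e^{m\,\cdot}$ is critical when $\sum_\gep(1-q)\hat J_\gep/(1-qe^{\gep m})=1$, and this reduces to Abraham's equation \eqref{eq:abraham}. We will not use this fact.
\end{rem}

\section{Bridges, cut points and the free energy}
\label{sec:bridges}

In this section $h_1,\ldots,h_N$ are arbitrary numbers in a fixed compact subset of $(0,\infty)$. The constants $c,C$ may change from line to line. They depend only on $\gb$ and on this set, and in later sections also on the law or the period of $\go$. We write $a\asymp b$ for $cb\le a\le Cb$. All the estimates also hold on translated intervals.

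\subsection{The renewal structure}
A {\sl bridge} $\cB$ from $x$ to $y\ge x$ is a trajectory of the chain from $(x+1,+)$ to $(y+1,+)$ whose sites, apart from the last one, lie in $(x,y]$. We call these the sites {\sl visited} by $\cB$, and we write $|\cB|$ for the number of steps. The weight $\wt(\cB)$ is $e^{m(y-x)}$ times the product of the transition probabilities. It depends only on the fields at visited sites. Let $Z(x,y)$ be the total weight of the bridges from $x$ to $y$, with $Z(x,x)=1$.

We call $z$ a {\sl cut point} if $\cB$ is a bridge from $x$ to $z$ followed by a bridge from $z$ to $y$. A {\sl piece} is a bridge with $x<y$ and no cut points other than $x$ and $y$; its length is $y-x$. Let $w(x,y)$ be the total weight of the pieces from $x$ to $y$. Every bridge splits uniquely into pieces, so
\begin{equation}\label{eq:ren}
Z(0,N)=\sum_{k}\ \sum_{0=\tau_0<\cdots<\tau_k=N}\ \prod_{j=1}^kw(\tau_{j-1},\tau_j).
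\end{equation}
A single step from $(x+1,+)$ to $(y+1,+)$ is a piece. Hence, by \eqref{eq:tail},
\begin{equation}\label{eq:basic}
Z(x,y)Z(y,z)\le Z(x,z),\qquad \frac c{(y-x)^{3/2}}\le w(x,y)\le Z(x,y)\le e^{m(y-x)} .
\end{equation}
Let $\mathbf P_N$ be the law proportional to $\wt$ on bridges from $0$ to $N$, and let $\tau$ be the set of cut points. We write
\[
p_x:=\mathbf P_N(x\in\tau)=Z(0,x)Z(x,N)/Z(0,N).
\]
Let also $\Pi(x)$ be the probability that the chain started at $(1,+)$ leaves $[1,x]$ on the right, with $\Pi(0)=1$. It is nonincreasing in $x$.

\begin{lemma}\label{lem:est}
The following estimates hold.
\begin{enumerate}
\item $\Pi(x)\asymp e^{-mx}Z(0,x)$, and $\Pi(x+r)\le C\,\Pi(x)/r$ for $r\ge1$.
\item Moving $x$ or $y$ by one changes $Z(x,y)$ by at most a factor $C$.
\item The $\mathbf P_N$-mean number of visits to $i\in[1,N]$ is at most $Cp_i$.
\item For $0\le s<N$,
\[
Z(0,N)\le C\sum_{0\le a\le s<a'\le N}Z(0,a)\,(a'-a)^{-3/2}\,Z(a',N).
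\]
\end{enumerate}
\end{lemma}

\begin{proof}
At each step the chain is killed with probability at least $c$. So its mean lifetime and the mean total distance that it travels are bounded. For $i\le x<j$, \eqref{eq:P} and \eqref{eq:tail} give
\begin{align}
P\big((i,\gep),(j,\gep')\big)&\le Ce^{-m(j-x)}P\big((i,\gep),(x+1,+)\big),\label{eq:land}\\
P\big((i,\gep),(j,\gep')\big)&\le C\,P\big((x+1,+),(j,\gep')\big).\label{eq:takeoff}
\end{align}

The quantity $e^{-mx}Z(0,x)$ is the probability of leaving $[1,x]$ exactly at $(x+1,+)$. So \eqref{eq:land}, applied to the exit step, proves the first part of (1). After an exit at $j$, the probability of going beyond $x+r$ is at most $(j-x+C)/r$ by Markov's inequality. Summing against \eqref{eq:land} proves the second part.

Let $G$ be the Green function of the chain killed on leaving $[1,N]$. Let $H(i,\gep)$ be the probability, starting from $(i,\gep)$, of leaving $[1,N]$ at $(N+1,+)$. We claim that
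\begin{equation}\label{eq:GH}
G\big((1,+),(i,\gep)\big)\le Ce^{-mi}Z(0,i),\qquad H(i,\gep)\le Ce^{-m(N-i)}Z(i,N).
\end{equation}
The first left hand side is at most $C\Pi(i-1)$, and we use (1) and \eqref{eq:basic}. The second bound is trivial for $i=N$. For $i<N$, decompose at the last visit to $[1,i]$. The mean time spent in $[1,i]$ is bounded, and \eqref{eq:takeoff} lets us start the next step from $(i+1,+)$ instead. What remains is a bridge from $i$ to $N$.

In (2), the lower bounds follow from \eqref{eq:basic}. The upper bounds follow from (1) and from $Z(i-1,N)\le e^{m(N-i+1)}H(i,+)$. For (3), multiply the two bounds in \eqref{eq:GH}.

For (4) with $s\ge1$, every bridge has a step from a site $a\le s$ to a site $a'>s$. This step has probability at most $Ce^{-m(a'-a)}(a'-a)^{-3/2}$. Apply \eqref{eq:GH} before and after it, and absorb the terms $a'=N+1$ into those with $a'=N$. The case $s=0$ follows from (2).
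\end{proof}

When $h_i=h\go_i$, the logarithm of each transition probability has a bounded derivative in $h$. Thus
\begin{equation}\label{eq:der}
|\partial_h\log\wt(\cB)|\le C|\cB|,\qquad |\partial_h\log Z(0,N)|\le C\,\mathbf E_N|\cB|\le C\sum_{x=1}^Np_x .
\end{equation}

\subsection{Comparison with the Ising model}
Set the fields to zero outside $[1,N]$, and let $\cZ_N(x,y):=\la\mu_y/\mu_x\ra$ for $0\le x\le y\le N$. In particular $\cZ_N(0,N)=\cZ_N$.

\begin{lemma}\label{lem:comp}
For $0\le x\le N$,
\[
\cZ_N(0,x)\asymp e^{-mx}Z(0,x),\qquad \cZ_N(x,N)\asymp e^{-m(N-x)}Z(x,N).
\]
\end{lemma}

\begin{proof}
Outside $[1,N]$ the chain only runs. So Proposition~\ref{pr:inv} gives, on $[1,N]\times\{\pm1\}$,
\begin{equation}\label{eq:vG}
v=v(0,+)\,G\big((1,+),\cdot\big)+v(N+1,-)\,G\big((N,-),\cdot\big).
\end{equation}
Here $v(0,+)=\la\ind_{\{\gs_0=+1\}}\ra\in[1/2,1]$. Moreover
\begin{equation}\label{eq:Zv}
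\cZ_N(0,x)=v(x+1,+)+q_{x+1}v(x+1,-).
\end{equation}
It follows that $\cZ_N(0,x)\ge\frac12e^{-mx}Z(0,x)$. For $x=N$ we have used $vP=v$ once more.

Let $\Phi_\pm$ be the flux of $v$ under $P$ from $[1,N]\times\{\pm1\}$ into the states $(j,\pm)$ with $j>N$, and let $\Phi:=\Phi_++\Phi_-$. By invariance, as $y\to\infty$, $v(y,+)$ increases to $\Phi_+$ and $v(y,-)$ decreases to $v(N+1,-)-\Phi_-$. The two limits add up to $\cZ_N$, and by \eqref{eq:mix} the second does not exceed the first. Therefore $v(N+1,-)\le\Phi$ and $\cZ_N\le2\Phi$.

From $(N,-)$ the chain needs at least one jump to exit on the right. So \eqref{eq:vG} gives $\Phi\le\Pi(N)+\varrho\,\Phi$, whence $\Phi\le C\Pi(N)$. This settles $x=N$. For $x<N$, \eqref{eq:vG} and \eqref{eq:Zv} give $\cZ_N(0,x)\le C\Pi(x)+C\Pi(N)\le C\Pi(x)$. The first estimate is proved.

By reflection, $\cZ_N(x,N)\asymp e^{-m(N-x)}\check Z$, where $\check Z$ is the bridge weight for the reversed fields $h_N,\ldots,h_{x+1}$. Now consider the Ising model with fields only on $(x,N]$. Its end-to-end ratio is invariant under reflection, so the first estimate gives $\check Z\asymp Z(x,N)$.
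\end{proof}

We set $Y_N:=e^{mN}\cZ_N\asymp Z(0,N)$, with $Y_0:=1$. The advantage of $Y_N$ is its monotonicity.

\begin{lemma}\label{lem:mono}
We have $\partial_{h_i}Y_N\le0$ for every $i$. Moreover there is a constant $r$ such that
\[
-\sum_{i=1}^N\partial_{h_i}Y_N\ge c\sum_{x=0}^NZ(0,x)Z(x,N)\qquad\text{for }N\ge r .
\]
\end{lemma}

\begin{proof}
The first claim is the FKG inequality, since $-\partial_{h_i}\log\cZ_N$ is the difference of the means of $\gs_i$ in the plus and minus states.

In a finite box, represent the fields and the plus boundary condition by edges to one ghost vertex. This graph is planar. By duality, $\cZ_N(x,y)$ is a two-point function $\la s_xs_y\ra^*$ of dual spins $s_0,\ldots,s_N$ that lie in this order on one face. Similarly $\la\mu_Ne^{2h_i\gs_i}\ra=\la s_0s_{i-1}s_is_N\ra^*$. For four spins in cyclic order on a face of a planar zero-field Ising model, one has \cite{GBK}
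\[
\la s_as_bs_cs_d\ra^*=\la s_as_b\ra^*\la s_cs_d\ra^*-\la s_as_c\ra^*\la s_bs_d\ra^*+\la s_as_d\ra^*\la s_bs_c\ra^* .
\]
Pass to the infinite volume limit and expand $e^{\pm2h_i\gs_i}=\cosh2h_i\pm\gs_i\sinh2h_i$. With $\theta_x:=\cZ_N(x,N)/\cZ_N(0,x)$, we get
\begin{equation}\label{eq:wron}
-\partial_{h_i}\cZ_N=\la\mu_N\gs_i\ra+\cZ_N\la\gs_i\ra=\frac{\cZ_N(0,i-1)\,\cZ_N(i,N)}{\sinh2h_i}\Big(1-\frac{\theta_{i-1}}{\theta_i}\Big).
\end{equation}
Lemma~\ref{lem:est}(1), Lemma~\ref{lem:comp} and reflection give $\theta_{x+r}\ge cr^2\theta_x$. Fix $r$ with $cr^2\ge2$. Then each window $(x,x+r]\subset(0,N]$ contains an $i$ with $\theta_{i-1}/\theta_i\le2^{-1/r}$. We sum \eqref{eq:wron} over these $i$. Since $Z(0,\cdot)Z(\cdot,N)$ varies by a bounded factor in each window, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:fe}]
By \eqref{eq:basic}, $N^{-1}\log Z(0,N)$ has a nonnegative limit. In the IID case this is Kingman's theorem. In the periodic case it is superadditivity along multiples of the period, together with Lemma~\ref{lem:est}(2). The limit is $\tf$ by Lemma~\ref{lem:comp}. It is monotone by Lemma~\ref{lem:mono} and continuous by \eqref{eq:der}.

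The bridge that only runs shows that $\tf(h)\ge m-2h\go_+$, so $h_w>0$. Next, continue \eqref{eq:ell} to $k=im$, where $\gamma=0$. With $z=e^{-2\gb}$ we obtain
\[
\sum_{n,\gep}J_\gep(n)e^{mn}=\frac{1-e^{-\gamma(\pi)}}{2\tn\sh}=\frac{z(1+z^2)}{(1-z^2)(1-z)} .
\]
This is increasing in $z$ and equals $1$ at $z=\sqrt2-1=e^{-2\gb_c}$, so it is less than $1$. Hence for large $h$ the function $(i,\gep)\mapsto e^{mi}$ is superharmonic for $P$, and $Z(0,N)\le1$. Thus $h_w<\infty$.
\end{proof}

\section{The annealed renewal at the wetting point}
\label{sec:annealed}

In this section the charges are IID and non-degenerate, and $h$ is fixed. Set $K(n):=\bbE w(0,n)$ and $\bar Z(N):=\bbE Z(0,N)$. The factors in \eqref{eq:ren} are independent, so $\bar Z$ is the renewal sequence associated with $K$.

\begin{proposition}\label{pr:rel}
If $\sum_nK(n)\le1$, then $\tf$ vanishes in a neighborhood of $h$. Consequently $\sum_nK(n)\in(1,\infty]$ at $h=h_w$.
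\end{proposition}

The strategy is that of \cite{GLT}: coarse grain, and penalize the blocks in which a quadratic form of the charges is large. The new difficulty is that the law of the pieces is not explicit.

Let $Z^\eta(0,N)$ be \eqref{eq:ren} with $w$ replaced by $e^\eta w$. By Jensen's inequality under the bridge measure at a nearby point $h'$, and by \eqref{eq:der},
\[
\log\frac{Z_h^\eta(0,N)}{Z_{h'}(0,N)}\ge\big(\eta-C|h-h'|\big)\sum_{x=1}^Np_x ,
\]
where $p_x$ is computed at $h'$. So it suffices to find $\eta>0$ such that $Z^\eta(0,N)$ does not grow exponentially. If $\sum K<1$, then $\bbE Z^\eta(0,N)\le1$ for small $\eta$ and we are done. {\sl For the rest of the section we assume that $\sum K=1$.}

\subsection{The law of one piece}
Let $\hP$ be the probability $\wt(\cB)\,\bbP(d\go_1\cdots d\go_n)$ on pairs formed by a piece $\cB$ from $0$ to some $n$ and the charges in $(0,n]$. Under $\hP$, given $\cB$ and the visited charges, the other charges are IID with their original law.

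Let $\xi_i$ be $\go_i$ normalized to have mean $0$ and variance $1$ under $\bbP$. Let $V$ be the number of sites visited by the piece, and $S$ the sum of $\xi_i$ over these sites. Put $U(n):=\sum_{N=0}^n\bar Z(N)$ and $\bar K(n):=\sum_{k>n}K(k)$.

\begin{lemma}\label{lem:piece}
For $n\ge1$ we have $U(n)\le C\sqrt n$ and $\bar K(n)\le C/\sqrt n$. Moreover $\hE V<\infty$ and $\mathfrak a:=\hE S<0$.
\end{lemma}

\begin{proof}
We have $U(n)\bar K(n)\le\sum_{x\le n}\bar Z(x)\bar K(n-x)=1$. Since $\bar K(n)\ge c/\sqrt n$ by \eqref{eq:basic}, the bound on $U$ follows.

For the bound on $\bar K$ we argue as in \cite{Si}. Average Lemma~\ref{lem:est}(4) and sum over $s<N\le M$:
\[
U(M)\le U(s)+C\,U(M)\sum_{a\le s}\bar Z(a)(s-a+1)^{-1/2}.
\]
As $U(M)\to\infty$, the last sum is at least $1/C$ for every $s$. Summing over $s\le n$ gives $U(n)\ge c\sqrt n$, hence $\bar K(n)\le C/\sqrt n$.

For $z\in(0,1)$ let $\hat U(z):=\sum_Nz^N\bar Z(N)$. Averaging Lemma~\ref{lem:est}(3) and passing to generating functions gives $\hat U(z)^2\,\hE[z^n|\cB|]\le C\hat U(z)^2$. Therefore $\hE V\le\hE|\cB|\le C$.

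It remains to find the sign of $\mathfrak a$. For $t\in[0,1]$, let $\bbP_t$ be the product measure with marginal density $e^{t\xi-\lambda(t)}$, where $\lambda(t):=\log\bbE e^{t\xi}=O(t^2)$. Then
\[
\partial_t\bbE_tY_N=\sum_i\mathrm{Cov}_t(\xi_i,Y_N)=\frac12\sum_i\bbE_t\big[(\xi_i-\xi_i')(Y_N-Y_N')\big],
\]
where in the $i$-th term the prime means that $\go_i$ is resampled. As a function of $h_i$ alone, $\partial_{h_i}Y_N$ has the form $\mathrm{const}/(be^{h_i}+b'e^{-h_i})^2$ with $b,b'>0$. So it varies by a bounded factor over the range of $h_i$. Lemma~\ref{lem:mono} now shows that $\bbE_tY_N$ is nonincreasing in $t$ and that, for $N\ge r$,
\[
-\partial_t\bbE_tY_N\ge c\sum_i\bbE_t|\partial_{h_i}Y_N|\ge c\sum_{x=0}^N\bbE_tY_x\;\bbE_tY_{N-x}.
\]
Hence $\chi(t):=\sum_Nz^N\bbE_tY_N$ is finite and nonincreasing, and $-\chi'\ge c\chi^2-C$ uniformly in $z$. This forces $\chi(t)\le C/t$. Indeed, if $\chi(t)^2\ge2C/c$, then $(1/\chi)'\ge c/2$ on $[0,t]$.

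Letting $z\nearrow1$ we get $\sum_N\bbE_tZ(0,N)\le C/t$. By the renewal equation and Jensen's inequality,
\[
1-ct\ge\sum_n\bbE_tw(0,n)=\hE\,e^{tS-\lambda(t)V}\ge\exp\big(t\mathfrak a-\lambda(t)\hE V\big).
\]
As $t\searrow0$ this gives $\mathfrak a\le-c$.
\end{proof}

\subsection{Detecting the pieces from the charges}
Let $R\ge8$ and $L$ be integers, and let $0\le x<L$. Under $\hP_x$ we lay down IID pieces with law $\hP$, starting from $x$, and we stop at the first cut point $y\ge RL$. The mean number of pieces is at most $U(RL)\le C\sqrt{RL}$.

\begin{lemma}\label{lem:detect}
There is $C$ with the following property. For every $R\ge8$ one can find $L$ and an event $\cA$, depending only on the charges in $(L,RL]$, such that
\[
\bbP(\cA)\le R^{-16},\qquad \max_{0\le x<L}\hP_x(\cA^c)\le CR^{-1/2}.
\]
\end{lemma}

\begin{proof}
We take an integer $n$, large depending on $R$, and then let $L\to\infty$ along multiples of $2^n$. All error terms are uniform in $x$. For $1\le s\le n$, split $(L,RL]$ into {\sl $s$-cells} of length $L_s:=2^{-s}L$. Put
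\[
X:=\sum_{s=1}^n\frac1{\sqrt{LL_s}}\sum_{s\text{-cells }I}\ \sum_{i,j\in I,\,i\ne j}\xi_i\xi_j,\qquad \cA:=\{X\ge n^{3/4}\}.
\]
We have $\bbE X^2\le2R\sum_{s,s'}2^{-|s-s'|/2}\le CRn$. So $\bbP(\cA)\le R^{-16}$ for large $n$.

Now work under $\hP_x$. Let $S_I$ be the sum of $\xi_i$ over the visited sites of $I$, and set
\[
Q_s:=\frac1{\sqrt{LL_s}}\sum_{s\text{-cells }I}S_I^2,\qquad Q:=\sum_sQ_s .
\]
Write $X=Q-X_0+X_1+X_2$. Here $X_0$ collects the diagonal terms of $Q$, and $X_1$, $X_2$ collect the terms of $X$ with one and two unvisited sites respectively. By Wald's identity, $\hE_xX_0\le C2^{n/2}\sqrt{R/L}\to0$. Conditionally on the trajectories and on the visited charges,
\begin{equation}\label{eq:noise}
\|X_2\|_2^2\le CRn,\qquad \|X_1\|_2\le2\sum_s\big(2^{-s/2}Q_s\big)^{1/2}\le C\sqrt Q .
\end{equation}
We now bound $Q$ from below.

Let $k$ be the number of pieces that start in $[L,RL)$. Consider the pieces that start before $L$ and the next $\lceil\sqrt L\rceil$ pieces of the IID sequence. Their mean number is at most $C\sqrt L$. If $k<\sqrt L$, their lengths, each truncated at $RL$, add up to at least $(R-1)L$. A truncated length has mean at most $C\sqrt{RL}$. So Wald's identity and Markov's inequality give
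\begin{equation}\label{eq:k}
\hP_x(k<\sqrt L)\le CR^{-1/2}.
\end{equation}

Call an $s$-cell $(a,a+L_s]$ {\sl marked} if $[a,a+L_s]$ contains a cut point. The number $\cN_s$ of marked $s$-cells is at most $C+C\sum_{\text{pieces}}\min(\text{length}/L_s,1)$. Hence $\nu_s:=\cN_s\sqrt{L_s/L}$ has mean at most $C\sqrt R$, and
\begin{equation}\label{eq:nu}
\hP_x\Big(\sum_s\nu_s>nR\Big)\le CR^{-1/2}.
\end{equation}

We claim that, for each $s$, in probability,
\begin{equation}\label{eq:lln}
\sum_{\text{marked }s\text{-cells }I}S_I=\mathfrak a\,k+o(\sqrt L).
\end{equation}
By the law of large numbers, the right hand side is the sum of $S$ over the $k$ pieces that start in $[L,RL)$. A piece contained in $(L,RL]$, of length at most $L_s$, lies in marked cells. So the error comes from two sources only. The pieces longer than $L_s$ contribute at most $C\sqrt{RL}\,\hE[V;\text{length}>L_s]=o(\sqrt L)$ in mean. The two pieces that straddle $L$ and $RL$ contribute at most $C\max_{\text{pieces}}V$, which is $o(\sqrt L)$ in probability because $\hE V<\infty$. This proves \eqref{eq:lln}.

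Outside an event of probability $CR^{-1/2}+o(1)$, we therefore have $X_0\le1$ and $\sum\nu_s\le nR$, and each sum in \eqref{eq:lln} exceeds $|\mathfrak a|\sqrt L/2$ in absolute value. Two applications of the Cauchy--Schwarz inequality then give
\[
Q_s\ge\frac{\mathfrak a^2}{4\nu_s},\qquad Q\ge\frac{\mathfrak a^2n^2}{4\sum_s\nu_s}\ge\frac{\mathfrak a^2n}{4R}.
\]
By \eqref{eq:noise} and Chebyshev's inequality, $X\ge Q/2$ with conditional probability at least $1-CR^3/n$. For large $n$ we have $Q/2\ge n^{3/4}$ and $R^3/n\le R^{-1/2}$, and the proof is complete.
\end{proof}

\subsection{Coarse graining}
\begin{proof}[Proof of Proposition~\ref{pr:rel}]
Let $b(x):=\lfloor x/L\rfloor$, and let $\cA_b$ be the event $\cA$ shifted by $bL$. A {\sl word} from $x$ is a sequence of pieces that starts at $x$ and stops at the first cut point $y\ge(b(x)+R)L$. It has at most $RL$ pieces, and we set $\eta:=1/(RL)$. To a word we attach the factor
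\[
g:=d^{1/8}\,R^{-\ind_{\cA_{b(x)}}},\qquad d:=b(y)-b(x)\ge R .
\]
It depends only on the charges in $(x,y]$.

For $0\le x<L$ and integers $t\ge2$ we have
\[
\hP_x(y>tRL)\le U(RL)\,\bar K((t-1)RL)\le Ct^{-1/2}.
\]
Thus $\hE_xd^{1/4}\le CR^{1/4}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:detect}, $\hE_xg\le CR^{-1/8}$. We fix $R$ so that this is at most $1/(2e)$.

Let $\Xi$ be the sum, over all finite sequences of consecutive words from $0$, of $\prod_{\text{words}}(e\cdot g\cdot\wt)$. Distinct words use disjoint sets of charges, so $\bbE\Xi\le2$. Let also
\[
\Gamma:=\sup\ \prod_{j=0}^{k-1}R^{\ind_{\cA_{b_j}}}(b_{j+1}-b_j)^{-1/8},
\]
where the supremum is over $k\ge0$ and over sequences with $b_0=0$ and $b_{j+1}-b_j\ge R$. Along such a sequence the events $\cA_{b_j}$ are independent, and $\bbE R^{16\cdot\ind_\cA}\le2$. Bounding the supremum by a sum,
\[
\bbE\,\Gamma^{16}\le\sum_{k\ge0}\Big(2\sum_{d\ge R}d^{-2}\Big)^k<\infty .
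\]

Every bridge from $0$ to $N$ is a sequence of words followed by a bridge of length less than $RL$. Along any sequence of words, $\Gamma\prod g\ge1$. Therefore
\[
\sup_NZ^\eta(0,N)\le e^{1+mRL}\,\Gamma\,\Xi<\infty\qquad\text{a.s.}
\]
This proves the first statement. The second follows because $\tf>0$ on $(0,h_w)$.
\end{proof}

\section{Two estimates on the overlap}
\label{sec:overlap}

The sum $\sum_xp_x^2$ is the mean number of cut points shared by two independent bridges in the same environment.

\subsection{A lower bound by insertion}
The idea is that a modification made where $p_x$ is small hardly changes the partition function, and so it is made with its annealed weight. For bulk disorder, a related mechanism, based on resampling one site, is used in \cite{LSWZ}. Here we insert a whole piece.

\begin{lemma}\label{lem:insert}
Insert $n$ charges after position $x\in[0,N]$ in $\go_1,\ldots,\go_N$, and let $Z'$ refer to the new sequence. Then
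\[
Z'(0,N+n)\le Z(0,N)\,(1+C_np_x).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:est}(2)--(3), the bridges that visit $(x,x+n]$ have total weight at most $C_nZ(0,x)Z(x,N)$.

Any other bridge gives, injectively, a bridge from $0$ to $N$ when the new sites are deleted. Only the jumps over $(x,x+n]$ are affected, and there is at least one. Each becomes shorter by $n$, so by \eqref{eq:tail} its probability is multiplied by at least $e^{mn}$. This makes up for the change from $e^{m(N+n)}$ to $e^{mN}$. Hence these bridges have total weight at most $Z(0,N)$.
\end{proof}

We write $p_x^N$ when the size matters. For $l=1,2$ we define
\[
\Sigma_l(M):=\sum_{N=0}^M\ \sum_{x=0}^N\bbE\big[(p_x^N)^l\big].
\]

\begin{proposition}\label{pr:lower}
In the setting of Theorem~\ref{th:main}, there is $C_0$ such that, for all $h$ in a neighborhood of $h_w$ and all large $M$,
\[
\Sigma_1(M)\le C_0\big(\Sigma_2(M)+M\big).
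\]
\end{proposition}

\begin{proof}
Each $K(n)$ is a sum of nonnegative continuous functions of $h$, so it is lower semicontinuous. By Proposition~\ref{pr:rel}, there are $n_0$ and $\kappa>1$ such that $\sum_{n\le n_0}K(n)\ge\kappa$ near $h_w$.

Let $n\le n_0$. In a system of size $N+n$, the charges in $(x,x+n]$ are independent of the others, which form an IID sequence of length $N$. So Lemma~\ref{lem:insert} gives
\[
\begin{split}
\bbE\,\mathbf P_{N+n}(x,\,x+n\text{ are consecutive cut points})&\ge K(n)\,\bbE\frac{p_x^N}{1+Cp_x^N}\\
&\ge K(n)\,\bbE\big[p_x^N-C(p_x^N)^2\big].
\end{split}
\]
Sum over $x$, over $n\le n_0$ and over $N\le M-n$. A bridge has fewer pieces than cut points, and $K(n)\le e^{mn}$. Hence
\[
\Sigma_1(M)\ge\kappa\,\Sigma_1(M-n_0)-C\Sigma_2(M).
\]
Since $\Sigma_1(M-n_0)\ge\Sigma_1(M)-n_0(M+1)$ and $\kappa>1$, the result follows.
\end{proof}

\subsection{A deterministic upper bound}
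In this subsection the fields are arbitrary, as in Section~\ref{sec:bridges}.

\begin{proposition}\label{pr:upper}
For every $\delta>0$ there are $C_\delta$ and $D_0$ such that, for all integers $D\ge D_0$ and all $N$,
\[
\#\{x:p_x\ge\delta\}\le e^{C_\delta D/\log D}\big(N2^{-D}+\log^+Z(0,N)+D\big)+2^{D+3}.
\]
\end{proposition}

For an integer interval $I\subset[0,N]$ we set
\[
W(I):=\sum_{x,y\in I,\ x\le y}Z(x,y),\qquad \cE(I):=\log\big(1+|I|^{-3/2}W(I)\big).
\]
The first lemma says that $p_x$ can be large only if $\cE$ is large around $x$ at nearly all scales. The second says that few sites have this property.

\begin{lemma}\label{lem:onept}
If $2^{D+2}\le x\le N-2^{D+2}$, then
\[
p_x\sum_{j=0}^D\frac{2^{3j/2}}{W([x-2^{j+1},x+2^{j+1}])}\le C .
\]
\end{lemma}

\begin{proof}
Let $\rho=2^j$. Let $\lambda$ be the measure with mass $Z(0,a)$ at each $a\in[x-3\rho,x-\rho)$. Let $\nu$ be the measure with mass $Z(a',x)$ at each $a'\in(x-2\rho,x]$. We denote their total masses by $|\lambda|$ and $|\nu|$.

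By the weak type Hardy--Littlewood maximal inequality, one of the $\rho$ integers $s\in[x-2\rho,x-\rho)$ satisfies
\[
\lambda([s-d,s+d])\le Cd\,|\lambda|/\rho,\qquad\nu([s-d,s+d])\le Cd\,|\nu|/\rho\qquad\text{for all }d\ge1 .
\]
Apply Lemma~\ref{lem:est}(4) to $Z(0,x)$ with this $s$. Group the terms with $a\ge x-3\rho$ according to the dyadic size $d\le8\rho$ of $a'-a$. They contribute at most
\[
C\sum_dd^{-3/2}\,d^2\rho^{-2}|\lambda||\nu|\le C\rho^{-3/2}|\lambda||\nu| .
\]
In the other terms, $a'-a\ge(x-a)/3$. Altogether,
\[
Z(0,x)\le C\sum_{x-2\rho\le a'\le x}Z(a',x)\ \sum_{a<x-\rho}\frac{Z(0,a)}{(x-a)^{3/2}} .
\]
In the same way,
\[
Z(x,N)\le C\sum_{x\le b'\le x+2\rho}Z(x,b')\ \sum_{b>x+\rho}\frac{Z(b,N)}{(b-x)^{3/2}} .
\]
Multiply the two bounds. By \eqref{eq:basic}, $Z(a',x)Z(x,b')\le Z(a',b')$ and
\[
(x-a)^{-3/2}(b-x)^{-3/2}\le C\,w(a,b)\,\min(x-a,b-x)^{-3/2}.
\]
Now $Z(0,a)w(a,b)Z(b,N)/Z(0,N)$ is the probability that $a$ and $b$ are consecutive cut points. With $d_x:=\mathrm{dist}(x,\tau)$, we obtain
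\[
\frac{p_x\,\rho^{3/2}}{W([x-2\rho,x+2\rho])}\le C\,\mathbf E_N\big[(\rho/d_x)^{3/2};\ d_x>\rho\big].
\]
The sum of the right hand side over dyadic $\rho$ is bounded.
\end{proof}

Fix a dyadic grid of $\Z$, and let $I_j(x)$ be its interval of $2^j$ points that contains $x$. A {\sl root} is a grid interval of $2^D$ points contained in $[1,N-1]$. For $\Theta\ge1$ and $x$ in a root, let
\[
n(x):=\#\{0\le j<D:\ \cE(I_j(x))\le\Theta\}.
\]

\begin{lemma}\label{lem:count}
We have
\[
\sum_{\text{roots }I}\ \sum_{x\in I}\Theta^{-n(x)}\le Ce^{CD/\Theta}\big(N2^{-D}+\log^+Z(0,N)+D\big).
\]
\end{lemma}

\begin{proof}
Let $I'$ and $I''$ be the halves of a grid interval $I$. Decomposing according to the piece that joins them, we get from \eqref{eq:basic}
\[
W(I)\ge W(I')+W(I'')+c\,|I|^{-3/2}W(I')W(I'').
\]
This is a one-sided version of the hierarchical recursion of \cite{DHV}. It implies that $\cE(I')+\cE(I'')\le\cE(I)+C_1$ for a constant $C_1$.

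For $|I|=2^j$ let $T(I):=\sum_{x\in I}\Theta^{-\#\{i<j:\ \cE(I_i(x))\le\Theta\}}$. With $\alpha:=1+(C_1+2)/\Theta$, we claim that
\begin{equation}\label{eq:induct}
T(I)\le\alpha^j\max\big(1,\cE(I)/\Theta\big).
\end{equation}
This is clear for $j=0$. By induction, a half $I'$ contributes to $T(I)$ at most $\alpha^{j-1}/\Theta$ if $\cE(I')\le\Theta$, and at most $\alpha^{j-1}\cE(I')/\Theta$ otherwise. So $T(I)\le\alpha^{j-1}(\cE(I)+C_1+2)/\Theta$, which gives \eqref{eq:induct}.

It remains to bound the sum of $\cE$ over the roots. Suppose that $k$ roots have $2^{-3D/2}W(I)\ge1$. Keep only the bridges that have cut points in each of these roots, and no other cut points except $0$ and $N$. They contain $k+1$ connecting pieces, whose lengths $l$ add up to at most $N$. Since $l^{-3/2}\ge2^{-3D/2}\exp(-\frac32l2^{-D})$,
\[
Z(0,N)\ge c^{k+1}\,2^{-3D/2}\,e^{-\frac32N2^{-D}}\prod_{\text{roots }I}\max\big(1,2^{-3D/2}W(I)\big).
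\]
Hence $\sum_{\text{roots}}\cE(I)\le\log^+Z(0,N)+C(N2^{-D}+D)$. We conclude by \eqref{eq:induct}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:upper}]
Take $\Theta:=\frac14\log D$ and $k:=\lfloor\frac14\log_2D\rfloor$. Shift the grid by a uniform element of $\{0,\ldots,2^D-1\}$. Fix $x$ as in Lemma~\ref{lem:onept} with $p_x\ge\delta$; it lies in a root for every shift.

For $k<j<D$, the interval $I_j(x)$ contains $B_j:=[x-2^{j-k},x+2^{j-k}]$ with probability at least $1-2^{1-k}$. If it does, and if $\cE(I_j(x))\le\Theta$, then $W(B_j)\le e^\Theta2^{3j/2}$. By Lemma~\ref{lem:onept}, this last inequality holds for at most $C\delta^{-1}e^\Theta2^{3k/2}$ values of $j$. So the mean of $n(x)$ over the shift is at most
\[
k+1+2^{1-k}D+C\delta^{-1}D^{5/8}\le C_\delta D^{3/4}.
\]
By Jensen's inequality, the mean of $\Theta^{-n(x)}$ is at least $\Theta^{-C_\delta D^{3/4}}$, which exceeds $e^{-D/\log D}$ for large $D$. We now average Lemma~\ref{lem:count} over the shift, and add the at most $2^{D+3}$ sites near the endpoints.
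\end{proof}

\section{The order of the transition}
\label{sec:order}

\subsection{The disordered case}
\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\delta:=1/(2C_0)$, with $C_0$ from Proposition~\ref{pr:lower}. We have $p_x^2\le\delta p_x+\ind_{\{p_x\ge\delta\}}$, and $N^{-1}\bbE\log^+Z(0,N)\to\tf(h)$. So Propositions~\ref{pr:lower} and~\ref{pr:upper} give, for $h$ near $h_w$ and $D\ge D_0$,
\begin{equation}\label{eq:dens}
\limsup_{M\to\infty}\frac{\Sigma_1(M)}{M^2}\le e^{CD/\log D}\big(2^{-D}+\tf(h)\big).
\end{equation}

Next, $\tf=\lim_M2M^{-2}\sum_{N\le M}\bbE\log Z(0,N)$. By \eqref{eq:der}, the $h$-derivative of this average is bounded in absolute value by $C\Sigma_1(M)/M^2\le C$. Integrate over $[h_w-u,h_w]$ and apply the reverse Fatou lemma. Since $\tf$ is nonincreasing and $\tf(h_w)=0$, \eqref{eq:dens} yields
\[
\tf(h_w-u)\le u\,e^{C_2D/\log D}\big(2^{-D}+\tf(h_w-u)\big),
\]
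with $C_2$ independent of $u$ and $D$. Choose
\[
D:=\Big\lfloor\frac1{2C_2}\,\log\frac1u\;\log\log\frac1u\Big\rfloor .
\]
For small $u$ we have $\log D\ge\log\log(1/u)$, and so $ue^{C_2D/\log D}\le\sqrt u\le1/2$. Hence $\tf(h_w-u)\le2^{-D}$, which is the upper bound in \eqref{eq:main}. The lower bound is the definition of $h_w$.
\end{proof}

\subsection{The periodic case}
As in \cite{CGZ}, periodicity reduces the problem to a finite matrix.

\begin{proof}[Proof of Proposition~\ref{pr:per}]
Let $T$ be the period, and run the chain with the periodic fields on all of $\Z$. For $b\in[0,m]$, define a positive matrix indexed by $(\Z/T\Z)\times\{\pm1\}$:
\[
\mathbf M(b,h)_{([i],\gep),([j],\gep')}:=\sum_{j'\in[j]}P\big((i,\gep),(j',\gep')\big)\,e^{(m-b)(j'-i)} .
\]
Its Perron--Frobenius eigenvalue $\zeta(b,h)$ is continuous, and $\zeta(m,h)<1$.

Let $G_\Z(j)$ be the mean number of visits to $j$, starting from $(1,+)$. Then $\sum_jG_\Z(j)e^{(m-b)(j-1)}$ is a row sum of $\sum_k\mathbf M^k$. So it is finite exactly when $\zeta<1$, and it is then comparable to $(1-\zeta)^{-1}$. The terms with $j\le1$ have a bounded sum. For $j\ge2$ we have $G_\Z(j)\asymp e^{-mj}Z(0,j)$. Indeed, bridges give the lower bound. For the upper bound, decompose at the last visit to $(-\infty,0]$ before reaching $[j,\infty)$, and use \eqref{eq:takeoff} to get $G_\Z(j)\le C\Pi(j-1)$. Consequently
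\[
\chi(b,h):=\sum_Ne^{-bN}Y_N\asymp\frac1{(1-\zeta(b,h))^+}.
\]
It follows that $\zeta(\tf(h),h)=1$ for $h<h_w$, and by continuity $\zeta(0,h_w)=1$.

For $h\ge h_w$ and $b>0$, $\chi$ is finite. Periodicity and Lemma~\ref{lem:est}(2) give $Z(x,N)\asymp Z(0,N-x)$, so Lemma~\ref{lem:mono} yields $-\partial_h\chi\ge c\chi^2-C$. As in Lemma~\ref{lem:piece}, we deduce that $\chi(b,h)\le C/(h-h_w)$ for $h_w<h\le h_w+1$, uniformly in $b$. Hence $1-\zeta(0,h)\ge c(h-h_w)$, and so $\partial_h\zeta(0,h_w)<0$.

Finally, by \eqref{eq:tail}, $\mathbf M(b,h)=\mathbf M(0,h)-\sqrt b\,\mathbf M_1(h)+o(\sqrt b)$, locally uniformly in $h$, with $\mathbf M_1$ positive and continuous. First order perturbation of the simple eigenvalue gives
\[
\zeta(b,h_w-u)=1+c_1u-c_2\sqrt b+o(u+\sqrt b),\qquad c_1,c_2>0 .
\]
Taking $b=\tf(h_w-u)$, we conclude that $\tf(h_w-u)\sim(c_1/c_2)^2u^2$.
\end{proof}

\section{Uniqueness and non-uniqueness of the infinite volume measure}
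\label{sec:gibbs}

We adapt the argument given by Fr\"ohlich and Pfister \cite{FP} for the homogeneous wall.

\begin{proof}[Proof of Corollary~\ref{co:gibbs}]
For nonnegative wall fields $\mathbf h$, let $\delta_i(\mathbf h):=\la\gs_i\ra^+_{\mathbf h}-\la\gs_i\ra^-_{\mathbf h}\ge0$. In finite volume, take independent configurations $\gs$ and $\gs'$ with plus and minus boundary conditions. Lebowitz's duplicate variable inequality \cite{Leb} states that $\mathrm{Cov}(\gs_i-\gs_i',\gs_j+\gs_j')\le0$. Thus $\delta_i$ is nonincreasing in each field.

Let $\mathbf h^r$ equal $\mathbf h$ on $[i-r,i+r]$ and zero elsewhere. By FKG, $\la\gs_i\ra^+_{\mathbf h^r}\le\la\gs_i\ra^+_{\mathbf h}$. Also $\la\gs_i\ra^-_{\mathbf h^r}\nearrow\la\gs_i\ra^-_{\mathbf h}$, because the limits in $r$ and in the volume are both increasing. Therefore $\delta_i(\mathbf h^r)\searrow\delta_i(\mathbf h)$, and
\[
-\frac1N\partial_h\bbE\log\cZ_N=\frac1N\sum_{i=1}^N\bbE\big[\go_i\,\delta_i(h\go\ind_{[1,N]})\big]\longrightarrow\Delta(h).
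\]
By bounded convergence, $\tf(h)=\int_h^\infty\Delta$.

The function $\Delta$ is nonincreasing. So $\Delta(h)>0$ for $h<h_w$, and then the two states differ a.s.\ by ergodicity. Monotonicity also gives $\Delta(h)\le\tf(h-u)/u$. With Theorem~\ref{th:main}, this proves the bound on $\Delta(h_w-u)$ and shows that $\Delta=0$ on $[h_w,\infty)$.

If $\Delta(h)=0$, then a.s.\ the two states give the same mean to each wall spin. The conditional mean of a spin is a strictly increasing function of each neighboring spin. Under a monotone coupling of the two states, equality of the means at one site therefore forces equality at its neighbors. Hence the two states coincide. Every Gibbs measure lies between them in the stochastic order, so there is only one.
\end{proof}

\end{document}
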